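\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bR}{\overline{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\mm}{\mathbf m}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Soliton resolution in a slowly varying medium]{Soliton resolution for the KdV equation in a slowly varying medium: refraction and reflection of arbitrary waves}
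\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q53, 35B40; Secondary 35Q51, 37K40}
\keywords{KdV equation, soliton resolution, slowly varying medium, reflection, refraction}

\begin{document}
\begin{abstract}
We study large solutions of the variable coefficients KdV equation
\[
u_t+(u_{xx}-\la u+a(\ve x)u^2)_x=0,\qquad \la>0,
\]
where $a$ is positive and asymptotically flat. Mu\~noz showed that a single soliton entering an increasing medium is refracted or reflected, except at a threshold. We prove two results for data in $H^1(\R)$ of any size, with no additional decay.
\begin{enumerate}
\item \emph{Soliton resolution}. In an increasing medium, with $\ve$ below an explicit constant independent of the data, every solution splits as $t\to+\infty$ into refracted solitons, reflected solitons, and a remainder. The remainder tends to zero uniformly on the whole line, and in $H^1(x>\beta t)$ for every $\beta>-\la$.
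\item \emph{Adiabatic law}. In a medium of any shape, attach a trajectory of a planar dynamical system to each eigenvalue of the initial Lax operator. If these trajectories escape with nonzero velocity, then for small $\ve$ the solution is global and resolves in the same way. As $\ve\to0$, the outgoing solitons are exactly those predicted by the trajectories.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper describes the long time behavior of finite energy solutions of
\begin{equation}\label{aKdV}
u_t+(u_{xx}-\la u+a(\ve x)u^2)_x=0,\qquad t\ge0,\quad x\in\R .
\end{equation}
The unknown $u$ is real and $\la,\ve$ are positive. The equation models long waves in a channel of changing depth. It is the case $m=2$ of the family with nonlinearity $u^m$ studied by Mu\~noz \cite{Mu1,Mu2,Mu3}.

The expected picture goes back to the formal work of Karpman--Maslov \cite{KM} and Kaup--Newell \cite{KN}. A wave consists of radiation and of one soliton for each eigenvalue of the Lax operator, and a slow perturbation makes these eigenvalues drift. The rigorous results of Dejak--Sigal \cite{DS}, Holmer \cite{H} and Mu\~noz treat solutions close to one soliton. Our purpose is to establish this picture for (\ref{aKdV}) with data of any size, and for all positive times.

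When $a$ is constant, the solitons of (\ref{aKdV}) are
\[
a^{-1}Q_c(x-x_0-(c-\la)t),\qquad Q_c(x):=\tfrac{3c}2\sech^2(\tfrac12\sqrt c\,x),\quad c>0 .
\]
They move to the right if the \emph{scaling} $c$ exceeds $\la$, and to the left if $c<\la$. A linear wave of frequency $\xi$ has group velocity $-3\xi^2-\la$, so we assign to it the scaling $c=-3\xi^2\le0$.

\step{Setting and hypotheses on $a(\cdot)$.} We always assume that $a$ is smooth with bounded derivatives, and that for some $K,\ga>0$
\begin{equation}\label{ahyp}
\inf a>0,\qquad |a^{(k)}(X)|\le Ke^{-\ga|X|},\quad k=1,2,3 .
\end{equation}
We write $a_\pm:=a(\pm\infty)$ and $a_\ve(x):=a(\ve x)$. The medium is called \emph{increasing} if it also satisfies the hypotheses of \cite{Mu1,Mu2}:
\begin{equation}\label{inc}
a'>0,\qquad |(\sqrt a)'''|\le K_0(\sqrt a)'\quad\hbox{for some }K_0>0 .
\end{equation}
The flow does not preserve $\int u^2$. It preserves the energy
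\[
E_a[u]:=\int_\R\mathfrak e,\qquad \mathfrak e:=\tfrac12u_x^2+\tfrac\la2u^2-\tfrac13a_\ve u^3 .
\]

\begin{defn}[Resolution into solitons]\label{RES}
A solution $u\in C([0,\infty),H^1(\R))$ of (\ref{aKdV}) \emph{resolves into solitons} if it is bounded in $H^1$, and there are $N\in\{0,1,\dots,\infty\}$, scalings $c_1\ge c_2\ge\dots>0$ ($N$ of them) with $\sum c_j^{3/2}<\infty$, and $C^1$ functions $\rho_j$, defined for large $t$, with the following properties as $t\to+\infty$.
\begin{enumerate}
\item \emph{Trajectories}. One has $\rho_j'\to c_j-\la$, $|\rho_j|\to\infty$, and $|\rho_i-\rho_j|\to\infty$ for $i\neq j$. The $j$-th soliton is \emph{refracted} if $\rho_j\to+\infty$ and \emph{reflected} if $\rho_j\to-\infty$. We put $R_j:=a_\pm^{-1}Q_{c_j}(x-\rho_j(t))$ accordingly.
\item \emph{Whole line}. With $l$ finite, and $l=N$ if $N<\infty$,
\[
\lim_{l\to N}\ \limsup_{t\to+\infty}\Big\|u(t)-\sum_{j\le l}R_j(t)\Big\|_{L^\infty(\R)}=0 .
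\]
\item \emph{Soliton region}. For every $\beta>-\la$,
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_j-\la\ge\beta}R_j(t)\Big\|_{H^1(x>\beta t)}=0 .
\]
\end{enumerate}
\end{defn}

We allow $N=\infty$ because a potential in $H^1$ may have infinitely many eigenvalues.

\subsection*{Description of the dynamics of one soliton}
In the slow variables $s=\ve t$ and $X=\ve x$, the position $P$ and the scaling $C$ of a soliton obey, at leading order,
\begin{equation}\label{ODE}
P'=C-\la,\qquad C'=\tfrac45\,C\big(C-\tfrac53\la\big)\frac{a'}{a}(P).
\end{equation}
For $m=2$, Mu\~noz's results contain the following statement.

\begin{thm}[One incoming soliton, \cite{Mu1,Mu2}]\label{MU}
Let the medium be increasing, with $a_-=1$ and $a_+=2$. Let $\tilde\la\in(\frac35,1)$ solve $\tilde\la^{5/2}=10\tilde\la-6$, and let $\la\in(0,1)\setminus\{\tilde\la\}$. For small $\ve$, the solution asymptotic to $Q_1(x-(1-\la)t)$ at $t=-\infty$ is, for all large $t$, within $K\ve^{1/2}$ of a soliton in $H^1$. This soliton is refracted if $\la<\tilde\la$ and reflected if $\la>\tilde\la$.
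\end{thm}

Unlike in the integrable case, the interaction leaves a nonzero defect \cite{Mu1,Mu2,Mu3}.

\subsection*{Main Results}
To a solution of (\ref{aKdV}) we associate
\begin{equation}\label{defq}
q:=-\tfrac13a_\ve u,\qquad H_q:=-\partial_x^2+q .
\end{equation}
We write the negative eigenvalues of $H_q$ as $-\frac14c_j(q)$, with $c_1(q)>c_2(q)>\dots$. Finite lists of scalings are completed by zeros when limits are taken. In Lemma \ref{MUQ} we define a positive measure $\mu_q$ on $\R$, of total mass $\int q^2$, which distributes this mass among the scalings. On $(0,\infty)$ it equals $\sum_j\frac23c_j(q)^{3/2}\delta_{c_j(q)}$. On $(-\infty,0]$ it is a nonlinear version of $|\hat q(\xi)|^2d\xi$, with $c=-3\xi^2$.

\begin{thm}[Soliton resolution]\label{MT1}
Assume (\ref{ahyp}), (\ref{inc}) and $K_0\ve^2<\la$. Then {\bf every} solution of (\ref{aKdV}) with $u(0)\in H^1(\R)$ resolves into solitons. Moreover $c_j=\lim_{t\to+\infty}c_j(q(t))$, the measures $\mu_{q(t)}$ converge narrowly to a measure $\mu_\infty$, and for every bounded continuous $\zeta$,
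\begin{equation}\label{vel}
\lim_{t\to+\infty}\int_\R\zeta\Big(\la+\frac xt\Big)q^2(t,x)\,dx=\int\zeta\,d\mu_\infty .
\end{equation}
\end{thm}

The second result computes the outgoing state from the data, and needs no monotonicity. We say that $(X,c)\in\R\times(0,\infty)$ is \emph{escaping} if, along the solution of (\ref{ODE}) issued from this point, $C(s)$ has a limit $C_\infty(X,c)\neq\la$ as $s\to+\infty$.

\begin{thm}[Refraction and reflection of arbitrary waves]\label{MT2}
Assume only (\ref{ahyp}). Let $u_0\in H^1(\R)$, $X_0\in\R$ and $q_0:=-\frac13a(X_0)u_0$. Suppose that $(X_0,c_j(q_0))$ is escaping for every negative eigenvalue of $H_{q_0}$, and put $c_j^+:=C_\infty(X_0,c_j(q_0))$. Let $u^\ve$ solve (\ref{aKdV}), with
\[
u^\ve(0,\cdot+x_\ve)\to u_0\ \hbox{ in }H^1(\R),\qquad \ve x_\ve\to X_0,\qquad\hbox{as }\ve\to0 .
\]
Then, for small $\ve$, the solution $u^\ve$ exists for all $t\ge0$ and satisfies all the conclusions of Theorem \ref{MT1}. Its measure $\mu^\ve_\infty$ converges narrowly, as $\ve\to0$, to
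\begin{equation}\label{muplus}
\mu^+:=\sum_j\tfrac23(c_j^+)^{3/2}\delta_{c_j^+}+\frac{a_-^2}{a(X_0)^2}\,\mu_{q_0}\big|_{(-\infty,0]} .
\end{equation}
In particular, the outgoing scalings of $u^\ve$ converge to the nonincreasing rearrangement of $(c_j^+)$.
\end{thm}

\begin{rem}[The threshold]
In an increasing medium there is an explicit $c_*(X_0)\in(\la,\frac53\la)$ such that every $c\neq c_*$ is escaping (Lemma \ref{DS}). Eigenvalues with $c_j(q_0)>c_*$ produce refracted solitons, and those with $c_j(q_0)<c_*$ produce reflected ones. The value $\tilde\la$ corresponds to $c_*(-\infty)=1$. Theorem \ref{MT1} has no such exception. For instance, it applies to the incoming soliton in the case $\la=\tilde\la$ left open in \cite{Mu2}, although it does not tell on which side that soliton leaves.
\end{rem}

\begin{rem}[On the medium]
Theorem \ref{MT1} is not perturbative. If $\sqrt a=A+B\tanh X$ with any $A>B>0$, it holds for all $\ve<\frac12\sqrt\la$. Theorem \ref{MT2} covers decreasing media, where the long time behavior of even one soliton was left open in \cite{Mu1}.
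\end{rem}

\begin{rem}[More on the literature]
For KdV itself, resolution was proved for sufficiently decaying data by inverse scattering \cite{ES,GT}. See \cite{CL} for mKdV, \cite{GGM} for the Benjamin--Ono equation, and \cite{Ry} for an inverse scattering transform for KdV in $L^2$. Without integrability, the main large data results concern energy critical waves with symmetry, e.g. \cite{DKM,JL}. Deift--Zhou \cite{DZ} and Chen--Liu--Tian \cite{CLT} obtained long time asymptotics for small perturbations of the defocusing cubic NLS equation with weighted data, where there are no solitons. Averaging results for perturbed KdV equations on the circle, such as \cite{Hu}, cover times of order $\ve^{-1}$. We have found no resolution theorem in the literature for large solutions of a KdV equation in an inhomogeneous medium.
\end{rem}

\begin{rem}[What is not proved]
We use the Lax operator of KdV, so the powers $m=3,4$ are not treated. We obtain no rates, and we do not claim that the remainder scatters to a linear wave.
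\end{rem}

\step{Main ideas in the proofs.} The medium changes $\mu_{q(t)}$ at a rate bounded by a local $L^2$ norm squared. In an increasing medium, the modified mass of \cite{Mu1} shows that this rate is integrable in time. The difficulty is to know \emph{where} each part of $\mu_{q(t)}$ is located. We prove that at large scales it is transported with velocity $c-\la$ (Proposition \ref{TR}). To close the conservation laws, we average the translates of the solution over a long time. This yields an invariant measure for KdV. By Poincar\'e's theorem it is carried by solutions that are recurrent modulo translations, and we show that these are single solitons. Finally, transport implies that a nonzero weak limit $\phi$ of translates of $q(t)$, along \emph{any} sequence $t\to+\infty$, has $\mu_\phi$ concentrated at one point. Hence $\phi$ is a soliton.

Several tools are borrowed. Our use of the diagonal Green's function follows Killip--Vi\c san \cite{KV}. The measure $\mu_q$ comes from the trace formulas of \cite{ZF}, used for $L^2$ potentials in \cite{DK,KS}. The splitting of transfer matrices in Appendix \ref{A} is in the spirit of \cite{TT}. Averages of translates tagged by their macroscopic position appear in \cite{SS}, and a different use of invariant measures for soliton resolution appears in \cite{Ch}. The localized mass and energy estimates are of the type introduced in \cite{Ka,MM}.

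\step{Notation.} The constant $K$ may change from line to line. We set $\tau_y\phi:=\phi(\cdot+y)$, $S_c:=-\frac13Q_c$ and $\bR:=[-\infty,+\infty]$. The Fourier transform is unitary and $\|\cdot\|$ is the $L^2$ norm. For $M\ge1$,
\[
\cB_M:=\{\|\phi\|_{H^1}\le M\}\ \subset\ \cK_M:=\{\|\phi\|\le M,\ \|\phi\|_{L^\infty}\le M\}.
\]
The ball $\cB_M$ carries the weak topology. It is compact and metrizable, and convergence in it is locally uniform convergence. Measures converge \emph{vaguely} when tested against $C_c$, and \emph{narrowly} when tested against bounded continuous functions. We fix a smooth nondecreasing $\chi_0$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\step{Plan of this work.} Section \ref{S2} introduces the balance laws, the measure $\mu_q$ and the rigidity statement. Section \ref{S3} studies (\ref{ODE}). Section \ref{S4} proves the transport law, and Section \ref{S5} the main theorems. Rigidity is proved in Appendix \ref{A}, and Appendix \ref{B} contains some explicit computations.

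\section{Preliminaries}\label{S2}

\subsection{The Cauchy problem}
Equation (\ref{aKdV}) is locally well posed in $H^s$, $s\ge1$, by the contraction method of \cite{KPV}; see \cite[Proposition 2.1]{Mu1}. A solution persists while its $H^1$ norm is bounded. By energy conservation and the Gagliardo--Nirenberg inequality, an $L^2$ bound implies an $H^1$ bound. Localized identities and inequalities are derived for smooth data and extended, in integrated form, by continuous dependence. For a smooth $\varphi$, bounded with its derivatives,
\begin{equation}\label{mass}
\partial_t\int\varphi u^2=-3\int\varphi'u_x^2-\int(\la\varphi'-\varphi''')u^2+\frac23\int(2a_\ve\varphi'-a_\ve'\varphi)u^3 .
\end{equation}
The function $q$ of (\ref{defq}) belongs to $C_tH^1\cap C^1_tH^{-2}$. With $h_k:=a_\ve^{(k)}/a_\ve$, it solves
\begin{equation}\label{eqq}
\begin{gathered}
q_t+q_{xxx}-\la q_x-6qq_x=f,\\
f:=3(h_1q)_{xx}-3(h_2q)_x+(h_3-\la h_1)q-3h_1q^2 .
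\end{gathered}
\end{equation}
We measure the interaction with the medium by
\[
I(t):=\int wq^2(t),\qquad
w:=\begin{cases}(\sqrt{a_\ve})'&\hbox{for Theorem \ref{MT1}},\\
\ve\sech(\ga\ve x),\ \hbox{ with }2\ga^2\ve^2\le\la,&\hbox{for Theorem \ref{MT2}}.\end{cases}
\]
In both cases $|w''|\le\la w$, and
\begin{equation}\label{w}
0<w\le K\ve e^{-\ga\ve|x|},\qquad |w'|\le\sqrt\la\,w,\qquad |h_1|+|h_2|+|h_3|\le Kw .
\end{equation}
Indeed $v=w'/w$ satisfies $v'\le\la-v^2$ on $\R$, so it would blow up if $|v|>\sqrt\la$ somewhere. For $q\in\cB_M$ we deduce
\begin{equation}\label{fsmall}
\|f\|_{H^{-2}}^2\le K\ve I\le K\ve^2 .
\end{equation}

\begin{lem}[Finite total interaction, cf. \cite{Mu1}]\label{FIN}
Under the assumptions of Theorem \ref{MT1}, $u$ exists for all $t\ge0$, is bounded in $H^1$, and $\int_0^\infty I<\infty$.
\end{lem}
\begin{proof}
Take $\varphi=\sqrt{a_\ve}$ in (\ref{mass}). The cubic term vanishes, and the right side is at most $-(\la-K_0\ve^2)\int wu^2$.
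\end{proof}

We denote by $U(t)$ the KdV flow, that is, the flow of (\ref{eqq}) with $f=0$. It is global and continuous on $H^1$, preserves the $L^2$ norm and the Schwartz class, and is bounded on bounded sets uniformly in $t$ \cite{KPV}. Distributional solutions are unique in $C([0,T],L^2)$ \cite{Zh}.

\subsection{Densities and balance laws}
A \emph{density} is a map defined on $\cK_M$ by
\[
F[q](x)=\sum_{r\ge2}\int_{\R^r}q(x+y_1)\cdots q(x+y_r)\,k_r(dy),\qquad\sum_rM^r|k_r|(\R^r)<\infty ,
\]
where the $k_r$ are signed measures. A \emph{monomial} $q(x+y_1)\cdots q(x+y_r)$ has $L^1$ norm at most $M^{r-2}\|q\|^2$. By dominated convergence, the limit statements below that are linear in $F$ need only be checked for monomials. For example, $q\mapsto F[q]\in L^1$ is continuous on $\cK_M$ for the $L^2$ norm. The \emph{symbol} of $F$ is the bounded function given by
\[
\langle F\rangle(-3\xi^2):=\int\cos(\xi(y_1-y_2))\,k_2(dy),\qquad
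\langle F\rangle(c):=\frac{\int F[S_c]}{\|S_c\|^2}\quad(c>0,\ S_c\in\cK_M).
\]

From now on $\ka>0$ and $\ka^2\ge\max(4M,\la)$. Let $G(x):=e^{-\ka|x|}/2\ka$, and let $g$ be the diagonal of the kernel of $(H_q+\ka^2)^{-1}$. The resolvent series gives
\[
g=\frac1{2\ka}-\mathcal Lq+D_\ka[q],\qquad \mathcal Lq:=G^2*q=\ka^{-1}(4\ka^2-\partial_x^2)^{-1}q,
\]
where $D_\ka$ is the density with kernels $k_r=(-1)^rG(y_1)G(y_2-y_1)\cdots G(y_r-y_{r-1})G(y_r)\,dy$. We have $|k_r|(\R^r)\le\ka^{-2r-1}$, and
\begin{equation}\label{ker}
\int e^{\ka\max_l|y_l|}\,|\partial_{y_i}^\alpha k_r|\le K_\ka(2/\ka^2)^r,\qquad\alpha=0,1,2 .
\end{equation}
To see this, bound $2\max|y_l|$ by the sum of the moduli of the $r+1$ arguments of $G$. Then use $|G'|=\ka G$, $G''=\ka^2G-\delta_0$ and $\int e^{\ka|z|/2}G=2/\ka^2$.

By (\ref{ker}), the differential $dD_\ka[q]$ maps $H^{-2}$ to $L^1$, continuously in $q$, and the following expressions are densities:
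\[
J_\ka[q]:=(12\ka^2+6q)D_\ka[q]-6q\mathcal Lq-3\mathcal L(q^2),\qquad
\Sigma_\ka[q]:=dD_\ka[q](3q_{xx}-\la q-3q^2).
\]

\begin{lem}[Balance law]\label{BAL}
While a solution of (\ref{eqq}) stays in $\cB_M$,
\begin{equation}\label{bal}
\partial_tD_\ka[q]+\partial_x\big(J_\ka[q]-\la D_\ka[q]-2\partial_x^2D_\ka[q]\big)=dD_\ka[q]f,
\end{equation}
\begin{equation}\label{src}
\|dD_\ka[q]f\|_{L^1}\le K_\ka I,\qquad \|dD_\ka[q]f-h_1\Sigma_\ka[q]\|_{L^1}\le K_\ka\ve^2 .
\end{equation}
\end{lem}
\begin{proof}
For Schwartz solutions of $q_t=-q_{xxx}+6qq_x$ one has (see \cite{KV})
\[
g_t=(2q-4\ka^2)g_x-2q_xg,\qquad g_{xxx}=4(q+\ka^2)g_x+2q_xg .
\]
Hence $g_t=\partial_x(2g_{xx}-6qg-12\ka^2g)$. After adding $\mathcal Lq_t$, the linear terms cancel and we get
\[
dD_\ka[q](-q_{xxx}+6qq_x)=\partial_x(2\partial_x^2D_\ka[q]-J_\ka[q]).
\]
This extends to $q\in\cB_M$ by continuity, and the chain rule gives (\ref{bal}).

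For (\ref{src}), move the derivatives in $f$ onto the kernels. The first bound follows from (\ref{ker}) and
\[
\int w(x+y_i)|q(x+y_i)q(x+y_j)|\,dx\le e^{\sqrt\la\max_l|y_l|}I,
\]
which is a consequence of (\ref{w}). The second follows from (\ref{ker}), $|h_2|+|h_3|\le K\ve^2$ and $|h_1(x+y)-h_1(x)|\le K\ve^2|y|$.
\end{proof}

\subsection{Spectral properties of the Lax operator}
Put $\omega(c):=-c/12$ for $c\le0$, and $\omega(c):=-c/4$ for $c>0$. For a bounded Borel function $\theta$ on $(-\infty,4M]$, let
\[
\Pi\theta(c):=\theta(c)\quad(c\le0),\qquad \Pi\theta(c):=\tfrac32c^{-3/2}\int_0^c\sqrt\sigma\,\theta(\sigma)\,d\sigma\quad(c>0).
\]
On $c>0$, a $C^1$ function $\varphi$ equals $\Pi(\varphi+\frac23c\varphi')$. We define the positive continuous functions
\begin{equation}\label{Phi}
\theta_\ka:=-\frac1{2\ka}\partial_\ka\frac1{8\ka(\omega+\ka^2)}=\frac{\omega+3\ka^2}{16\ka^3(\omega+\ka^2)^2},\qquad\Phi_\ka:=\Pi\theta_\ka .
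\end{equation}
For $c>0$ one has $\Phi_\ka=3/(16\ka^3(\omega+\ka^2))$.

\begin{lem}[Uniqueness]\label{UNI}
A finite signed measure on $(-\infty,4M]$ that annihilates $\theta_\ka$ for all large $\ka$ is zero. The same holds for $\Phi_\ka$. Thus the $\Phi_\ka$ span a dense subspace of $C_0((-\infty,4M])$.
\end{lem}
\begin{proof}
Integrating (\ref{Phi}) in $\ka$ shows that the image of the measure by $\omega$ has zero Stieltjes transform. If $\mu$ annihilates the $\Phi_\ka$, we get $\Pi^*\mu=0$, and the range of $\Pi$ contains $C_c^1$.
\end{proof}

Let $\mathcal Y$ be the class of bounded real functions that decay faster than any power. For $p\in\mathcal Y$ and real $k\ne0$, the solution of $H_p\psi=k^2\psi$ that behaves like $e^{-ikx}$ at $-\infty$ behaves like $A(k;p)e^{-ikx}+B(k;p)e^{ikx}$ at $+\infty$, and $|A|^2-|B|^2=1$. Define
\begin{equation}\label{mup}
\int\varphi\,d\mu_p:=\sum_j\tfrac23c_j(p)^{3/2}\varphi(c_j(p))+\frac{16}\pi\int_0^\infty\varphi(-12k^2)\,k^2\log|A(k;p)|\,dk .
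\end{equation}
We use two classical facts about the extension of $A$ to $\operatorname{Im}k>0$. First, $A(i\ka;p)=\det(1+p(\ka^2-\partial_x^2)^{-1})$ \cite{JP}. Second \cite{DT,ZF},
\[
A(k;p)=\prod_j\frac{2k-i\sqrt{c_j(p)}}{2k+i\sqrt{c_j(p)}}\ \exp\Big(\frac1{\pi i}\int_\R\frac{\log|A(k';p)|}{k'-k}\,dk'\Big).
\]
Comparing them as $k\to i\infty$ gives $\frac12\int p=\frac1\pi\int_\R\log|A|-\sum\sqrt{c_j(p)}$. The second formula therefore becomes
\begin{equation}\label{trace}
A(k;p)=\exp\Big(\frac i{2k}\int p-\frac i{8k}\int\frac{d(\Pi^*\mu_p)}{\omega-k^2}\Big),\qquad k^2\notin[-\tfrac14c_1(p),\infty).
\end{equation}

\begin{lem}[The measure $\mu_q$]\label{MUQ}
For $q\in\cK_M$ there is a unique finite positive measure $\mu_q$ on $(-\infty,4M]$ such that, for all $\ka$,
\begin{equation}\label{defmu}
\int D_\ka[q]\,dx=\int\Phi_\ka\,d\mu_q .
\end{equation}
It does not depend on $M$, is unchanged by translations of $q$, and is given by (\ref{mup}) on $\mathcal Y$. Moreover:
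\begin{enumerate}
\item $\mu_q(\R)=\|q\|^2$, $\ \mu_q|_{(0,\infty)}=\sum\frac23c_j(q)^{3/2}\delta_{c_j(q)}$, and $c_1(q)\le4\|q\|_{L^\infty}$.
\item The map $q\mapsto\mu_q$ is vaguely continuous on $\cK_M$ for the $L^2$ norm. The family $\{\mu_q:q\in\cB_M\}$ is tight.
\item If $q_n\in\cK_M$ tends to $\phi$ locally uniformly, then $\mu_{q_n}-\mu_{q_n-\phi}\to\mu_\phi$ vaguely.
\end{enumerate}
\end{lem}
\begin{proof}
For $p\in\mathcal Y$, expanding the determinant gives
\[
\int D_\ka[p]=\frac1{2\ka}\partial_\ka\Big(\log A(i\ka;p)-\frac1{2\ka}\int p\Big),
\]
so (\ref{trace}) yields (\ref{defmu}). The quadratic term of $\log A(i\ka;p)$ is $-\frac12\int p\mathcal Lp$. Thus $\langle D_\ka\rangle=\Phi_\ka$ on $c\le0$ and, uniformly on $\cK_M$,
\begin{equation}\label{large}
\tfrac{16}3\ka^5\int D_\ka[q]=\int\tilde\Phi_\ka(-3\xi^2)|\hat q|^2d\xi+O(\ka^{-2}),\qquad\tilde\Phi_\ka:=\tfrac{16}3\ka^5\Phi_\ka .
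\end{equation}
Here $0<\tilde\Phi_\ka\le1+K\ka^{-2}$ and $|1-\tilde\Phi_\ka(c)|\le K|c|\ka^{-2}$. Letting $\ka\to\infty$, we see that any positive measure satisfying (\ref{defmu}) has mass $\|q\|^2$.

By Lemma \ref{UNI} and the continuity of $D_\ka$, the measures of $q\one_{[-n,n]}$ have a vague limit. It is the unique solution of (\ref{defmu}), and it depends continuously on $q$. Negative eigenvalues are continuous under $L^2$ convergence, so (1) holds. On $\cB_M$, (\ref{large}) gives $\int(1-\tilde\Phi_\ka)\,d\mu_q=O(\ka^{-2})$. Since $\tilde\Phi_\ka(-\infty)=0$, tightness follows.

In (3), $|q_n-\phi|\wto0$ in $L^2$. So in each monomial of $\phi+(q_n-\phi)$ the mixed terms tend to $0$ in $L^1$. We conclude by (\ref{defmu}) and Lemma \ref{UNI}, with $2M$ in place of $M$.
\end{proof}

The next lemma is proved in Appendix \ref{B}. It involves the operator
\begin{equation}\label{gain}
\mathcal G\varphi:=2(c-\la)\varphi\quad(c\le0),\qquad
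\mathcal G\varphi:=\tfrac45c(c-\tfrac53\la)\,c^{-3/2}\partial_c(c^{3/2}\varphi)\quad(c>0).
\end{equation}

\begin{lem}[Symbols]\label{SYM}
One has $\langle D_\ka\rangle=\Phi_\ka$, $\ \langle J_\ka\rangle=c\,\Phi_\ka$ and $\langle\Sigma_\ka\rangle=\mathcal G\Phi_\ka$.
\end{lem}

\subsection{Rigidity of solitons}

\begin{prop}\label{RIG}
Let $\phi\in H^1(\R)\setminus\{0\}$.
\begin{enumerate}
\item If $\mu_\phi$ is concentrated at one point $c$, then $c>0$ and $\phi$ is a translate of $S_c$.
\item If $\tau_{x_n}U(t_n)\phi\to\phi$ in $L^2$ for some $t_n\to+\infty$ and $x_n\in\R$, then $\phi$ is a translate of some $S_c$.
\end{enumerate}
\end{prop}
\begin{proof}
See Appendix \ref{A}.
\end{proof}

\section{Study of the dynamical system}\label{S3}

The facts in this section are essentially those of \cite[Section 3]{Mu2}, for arbitrary initial points. Let $\cE(c):=c^{3/2}(\la-\frac35c)$. This function increases on $(0,\la]$, and then decreases to $-\infty$.

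\begin{lem}\label{DS}
The flow of (\ref{ODE}) on $\R\times(0,\infty)$ is complete and preserves $\cE(C)/a(P)^2$. Let $(P,C)$ be issued from $(X,c)$.
\begin{enumerate}
\item For $c$ in a bounded set, $C(s)\le Kc$ for all $s$. If $c$ is small, $(X,c)$ is escaping.
\item If $(X,c)$ is escaping, then $\cE(C_\infty)=\cE(c)\,a_\pm^2/a(X)^2$, where $\pm$ is the sign of $C_\infty-\la$.
\item Suppose $a'>0$, and define $c_*(X)\in(\la,\frac53\la)$ by $\cE(c_*)=\cE(\la)\,a(X)^2/a_+^2$. Every $c\ne c_*$ is escaping, with $C_\infty>\la$ if $c>c_*$ and $C_\infty<\la$ if $c<c_*$.
\end{enumerate}
\end{lem}
\begin{proof}
The first integral is checked by differentiation. It bounds $C$ from above, so $|C'|\le KC$ and the flow is complete. If $c$ is small, then $\cE(C)\le Kc^{3/2}<\cE(\la/2)$. By continuity $C<\la/2$, hence $C\le Kc$, $P\to-\infty$, and $C$ converges. This gives (1), and (2) is immediate.

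If $c>c_*$, the first integral keeps $\cE(C)$ below a constant smaller than $\cE(\la)$. So $\inf C>\la$, $P\to+\infty$, and $C$ converges. If $c<c_*$, then $C$ decreases strictly. Suppose that its limit is at least $\la$. Then $c>\la$ and $P$ increases. It cannot stay bounded, since $C'$ would then have a negative limit. Thus $\cE(C)\to\cE(c)a_+^2/a(X)^2>\cE(\la)=\max\cE$, which is impossible.
\end{proof}

We let the flow act on measures in $(X,c)\in\R^2$ by
\begin{equation}\label{Ts}
\begin{split}
\int\Psi\,d(\mathcal T_s\mm):={}&\int_{c>0}\Big(\frac{C(s)}c\Big)^{3/2}\Psi(P(s),C(s))\,d\mm\\
&+\int_{c\le0}\frac{a(X+s(c-\la))^2}{a(X)^2}\Psi(X+s(c-\la),c)\,d\mm .
\end{split}
\end{equation}
For constant $a$ this is \emph{free transport}, namely the image by $(X,c)\mapsto(X+s(c-\la),c)$.

\section{Description of the interaction at large scales}\label{S4}

\subsection{Distribution of the mass in phase space}

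\begin{defn}
Let $p_n\in\cB_M$ and $T_n\to+\infty$. A finite positive measure $\mm$ on $\bR\times(-\infty,4M]$ is the \emph{distribution of $(p_n)$ at scale $T_n$} if, for all $\zeta\in C(\bR)$ and all $\ka$,
\[
\int\zeta(x/T_n)D_\ka[p_n]\,dx\to\int\zeta(X)\Phi_\ka(c)\,d\mm .
\]
\end{defn}

By Lemma \ref{UNI}, $\mm$ is determined by countably many pairs $(\zeta,\ka)$. Together with the compactness in the next lemma, this allows diagonal arguments.

\begin{lem}\label{DIS}
Every sequence in $\cB_M$ has a subsequence with a distribution at scale $T_n$. If $\mm$ is the distribution of $(p_n)$, then:
\begin{enumerate}
\item \emph{Marginals}. The $c$-marginal of $\mm$ is the narrow limit of $\mu_{p_n}$. The $X$-marginal is the narrow limit on $\bR$ of the images of $p_n^2dx$ by $x\mapsto x/T_n$.
\item \emph{Profiles}. If $\tau_{x_n}p_n\wto\phi$ and $x_n/T_n\to X\in\bR$, then $\mm\ge\delta_X\otimes\mu_\phi$.
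\end{enumerate}
\end{lem}
\begin{proof}
Let $L_n:=\sqrt{T_n}$ and $p_n^x:=p_n\one_{[x,x+L_n]}$. Define positive measures $\mm_n$, of mass $\|p_n\|^2$, by
\[
\int\Psi\,d\mm_n:=\frac1{L_n}\int_\R\int\Psi(x/T_n,c)\,\mu_{p_n^x}(dc)\,dx .
\]
For every density $F$ and $\zeta\in C(\bR)$,
\begin{equation}\label{block}
\frac1{L_n}\iint\zeta(x/T_n)F[p_n^x](z)\,dz\,dx-\int\zeta(z/T_n)F[p_n](z)\,dz\to0 .
\end{equation}
Indeed, for a monomial the first term equals the integral of $F[p_n](z)$ against
\[
\frac1{L_n}\int\zeta(x/T_n)\prod_i\one_{[x,x+L_n]}(z+y_i)\,dx=\zeta(z/T_n)+o(1),
\]
uniformly in $z$. Taking $F=D_\ka$, we see that every vague limit $\mm$ of $\mm_n$ is a distribution. With $\zeta=1$, its $c$-marginal is the vague limit of $\mu_{p_n}$, hence the narrow limit by tightness. So no mass is lost, and $\mm_n\to\mm$ narrowly. Then (\ref{block}) with $F[p]=p^2$ identifies the $X$-marginal.

For (2), take $x=x_n-\sigma L_n$ with $0<\sigma<1$. Then $\tau_{x_n}p_n^x\to\phi$ locally uniformly. By Lemma \ref{MUQ}(3), $\liminf\int\varphi\,d\mu_{p_n^x}\ge\int\varphi\,d\mu_\phi$ for $0\le\varphi\in C_c$. It remains to apply Fatou's lemma in $\sigma$.
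\end{proof}

The following is the main result of this section.

\begin{prop}[Transport]\label{TR}
Let $q_n:[t_n,t_n']\to\cB_M$ solve (\ref{eqq}), with bounded parameters $\ve_n$. Let $T_n\to+\infty$ and $(t_n'-t_n)/T_n\to s_*\in[0,\infty)$. Suppose that $(q_n(t_n))$ has a distribution $\mm_0$ at scale $T_n$, with no mass at $X=\pm\infty$. In each of the following cases, $(q_n(t_n'))$ has a distribution $\mm_1$ at scale $T_n$.
\begin{enumerate}
\item If $\int_{t_n}^{t_n'}I_n\to0$, then $\mm_1$ is the free transport of $\mm_0$ during the time $s_*$.
\item If $T_n=1/\ve_n$, then $\mm_1=\mathcal T_{s_*}\mm_0$.
\end{enumerate}
\end{prop}

We may assume $t_n=0$. In both cases, (\ref{fsmall}) gives
\begin{equation}\label{fav}
\frac1{T_n}\int_0^{t_n'}\|f_n\|_{H^{-2}}\,dt\to0 .
\end{equation}

\subsection{Time averages}
We first show that, on average, the solution is made of isolated solitons and linear waves.

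\begin{lem}\label{AVE}
Along a subsequence, there is a finite signed measure $\mm$ on $[0,s_*]\times\bR\times(-\infty,4M]$, with $\int|c|\,d|\mm|<\infty$, such that
\begin{equation}\label{ave}
\frac1{T_n}\int_0^{t_n'}\!\!\int\zeta\Big(\frac t{T_n},\frac x{T_n}\Big)F[q_n(t)]\,dx\,dt\to\int\zeta(s,X)\langle F\rangle(c)\,d\mm
\end{equation}
for every density $F$ and every continuous $\zeta$ on $Z:=[0,s_*+1]\times\bR$.
\end{lem}

\begin{proof}
{\bf Step 1. A limit measure.} Let $e(\phi):=\int e^{-|y|}\phi^2dy$. This function is continuous on $\cB_M$, vanishes only at $0$, and satisfies $\int e(\tau_x\phi)\,dx=2\|\phi\|^2$. Let $\PP_n$ be the image of $T_n^{-1}dt\,dx$ by
\[
(t,x)\mapsto(t/T_n,\,x/T_n,\,\tau_xq_n(t)),
\]
restricted to the locally compact space $Z\times(\cB_M\setminus\{0\})$. Since $\int e\,d\PP_n\le K$, a subsequence converges vaguely to a measure $\PP$ with $\int e\,d\PP<\infty$. It is invariant under $\phi\mapsto\tau_y\phi$, because $y/T_n\to0$.

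\step{Step 2. Invariance under KdV.} Let $U:=U(1)$, and choose $M'$ with $U(t)\cB_M\subset\cB_{M'}$ for all $t$. Suppose that $v_n:[0,1]\to\cB_{M'}$ solve the first line of (\ref{eqq}) with right sides tending to $0$ in $L^1_tH^{-2}$, and that $v_n(0)\wto\phi$. By Ascoli's theorem, a subsequence converges in $C([0,1],\cB_{M'})$ to a solution of KdV. The limit is bounded in $H^1$ and Lipschitz in $H^{-2}$, hence continuous in $L^2$. By uniqueness, $v_n(1)\wto U\phi$. In particular $U:\cB_M\to\cB_{M'}$ is continuous.

Let $\Theta\in C(\cB_{M'})$ vanish near $0$. Then $\Theta\circ U$ also vanishes near $0$. Consider
\[
\Theta(\tau_xq_n(t+1))-\Theta(U\tau_xq_n(t)).
\]
This difference is bounded, and by Chebyshev's inequality for $e$ it vanishes outside a set of $x$ of measure at most $K$. By the preceding paragraph and compactness, it is uniformly small when $\int_t^{t+1}\|f_n\|_{H^{-2}}$ is small. Integrating and using (\ref{fav}), we get $\int\Theta\,d\PP=\int\Theta\circ U\,d\PP$. So the $\phi$-marginal of $\PP$ is a $U$-invariant Borel measure on $H^1\setminus\{0\}$. (The weak and strong Borel sets coincide.)

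\step{Step 3. Recurrence.} Let $\Lambda\ge0$ be Borel and translation invariant on $H^1\setminus\{0\}$. The translation invariance of $\PP$ and the identity $\|U\phi\|=\|\phi\|$ give
\[
\int\Lambda\,e(U\phi)\,d\PP=\iint\Lambda\frac{e(U\phi)\,e(\tau_y\phi)}{2\|\phi\|^2}dy\,d\PP
=\iint\Lambda\frac{e(\tau_{-y}U\phi)\,e(\phi)}{2\|\phi\|^2}dy\,d\PP=\int\Lambda\,e\,d\PP .
\]
Applying this to $\Lambda\circ U$ and using Step 2, we get $\int(\Lambda\circ U)\,e\,d\PP=\int\Lambda\,e\,d\PP$. Thus $U$ preserves the \emph{finite} measure $e\PP$ on the $\sigma$-algebra of translation invariant Borel sets.

Apply Poincar\'e's recurrence theorem to the sets $\{\phi:\inf_y\|\tau_y\phi-\psi_i\|<1/l\}$, where $(\psi_i)$ is dense in $L^2$ and $l\ge1$ is an integer. It shows that $\PP$-almost every $\phi$ satisfies the hypothesis of Proposition \ref{RIG}(2), and so has the form $\tau_yS_c$. By translation invariance, in these coordinates
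\[
\PP=\mathbf n(ds\,dX\,dc)\otimes dy,\qquad\int\|S_c\|^2d\mathbf n=\frac12\int e\,d\PP<\infty .
\]

\step{Step 4. Monomials of degree at least three.} The left side of (\ref{ave}) is $\int\zeta\prod_i\phi(y_i)\,d\PP_n$. Uniformly in $n$,
\[
\int_{e\le\delta}\prod_i|\phi(y_i)|\,d\PP_n\le K\sup\{|\phi(y_1)|:\phi\in\cB_M,\ e(\phi)\le\delta\},
\]
and this tends to $0$ with $\delta$. Hence the limit in (\ref{ave}) is $\int\zeta\,(\int F[S_c])\,d\mathbf n$.

\step{Step 5. Quadratic monomials.} We use a semiclassical measure. Take a real $\chi\in C_c^\infty$ with $\|\chi\|=1$, and put $\chi_n:=T_n^{-1/4}\chi(\cdot/\sqrt{T_n})$. Let $W_n$ be the image by $(t,x,\xi)\mapsto(t/T_n,x/T_n,\xi)$ of
\[
T_n^{-1}\big|\big(\chi_n(\cdot-x)q_n(t)\big)^\wedge(\xi)\big|^2dt\,dx\,d\xi .
\]
Since $\int(1+\xi^2)\,dW_n\le K$, a subsequence converges narrowly to a measure $W$ with the same bound. Uniformly in $t$ and $z$,
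\[
\int\zeta(t/T_n,x/T_n)\chi_n(z+y_1-x)\chi_n(z+y_2-x)\,dx=\zeta(t/T_n,z/T_n)+o(1).
\]
So, by Plancherel's theorem, the limit in (\ref{ave}) for a quadratic monomial is $\int\zeta\cos(\xi(y_1-y_2))\,dW$.

Finally, let $\mm:=\|S_c\|^2\mathbf n$ on $c>0$. On $c\le0$, let $\mm$ be the image by $\xi\mapsto-3\xi^2$ of
\[
W-\int_{c>0}|\hat S_c(\xi)|^2d\xi\ \mathbf n(ds\,dX\,dc).
\]
The moment bound holds because $\|S_c'\|^2\le Kc\|S_c\|^2$. Steps 4 and 5 give (\ref{ave}) for all monomials, hence for all densities.
\end{proof}

\subsection{Proof of Proposition \ref{TR}}
It suffices to identify the distribution $\mm_1$ of an arbitrary subsequence of $(q_n(t_n'))$. Put $h:=0$ in case (1) and $h:=a'/a$ in case (2). Let $\zeta(s,X)$ be smooth, with $\zeta_X=0$ for large $|X|$. We test (\ref{bal}) against $\zeta(t/T_n,x/T_n)$. The term with three derivatives is $O(T_n^{-2})$. By (\ref{src}) and Lemmas \ref{SYM} and \ref{AVE},
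\begin{equation}\label{weak}
\int\Psi(s_*,\cdot)\,d\mm_1-\int\Psi(0,\cdot)\,d\mm_0=\int\big(\Psi_s+(c-\la)\Psi_X+h(X)\mathcal G\Psi\big)\,d\mm
\end{equation}
for $\Psi=\zeta\Phi_\ka$. Taking $\zeta=\chi_0(|X|/L)$ and letting $L\to\infty$, we see that $\mm_1$ has no mass at $X=\pm\infty$.

On $c>0$ we have $\mathcal G\Pi\theta=\frac65(c-\frac53\la)\theta$. So, for fixed $\zeta$ and $\Psi=\zeta\,\Pi\theta$, the difference of the two sides of (\ref{weak}) is the integral of $\theta$ against a finite signed measure. By Lemma \ref{UNI} this measure is zero. Thus (\ref{weak}) holds for $\Psi=\zeta\varphi$, where $\varphi$ is smooth and compactly supported either in $(0,\infty)$ or in $(-\infty,0]$, and is extended by zero. By $C^1$ approximation with sums of products, it holds for every smooth compactly supported $\Psi$ on $[0,s_*]\times\R\times(0,\infty)$ or on $[0,s_*]\times\R\times(-\infty,0]$.

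Prescribe such a function at $s=s_*$. In case (2), extend it so that $c^{3/2}\Psi$ is constant along the flow (\ref{ODE}) if $c>0$, and $a^2\Psi$ is constant along the lines $X'=c-\la$ if $c\le0$. The support stays compact by Lemma \ref{DS}. By (\ref{gain}) the right side of (\ref{weak}) vanishes, and we obtain $\mm_1=\mathcal T_{s_*}\mm_0$. Case (1) is the same, with $a$ replaced by a constant. \qed

\section{Proof of the Main Theorems}\label{S5}

Theorem \ref{MT1} follows from Lemma \ref{FIN} and the next result, which holds for either choice of $w$.

\begin{prop}\label{CON}
Suppose that $q(t)\in\cB_M$ for all $t\ge0$ and that $\int_0^\infty I<\infty$. Then all the conclusions of Theorem \ref{MT1} hold, and
\begin{equation}\label{tail}
\Big|\int\Phi_\ka\,d(\mu_\infty-\mu_{q(t)})\Big|\le K_\ka\int_t^\infty I .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1. Asymptotic distribution.} By (\ref{bal}), (\ref{src}) and (\ref{defmu}), $|\partial_t\int\Phi_\ka d\mu_{q(t)}|\le K_\ka I$. With Lemma \ref{UNI} and tightness, this gives the narrow limit $\mu_\infty$ and (\ref{tail}). Also, $q$ is bounded in $H^1$ and Lipschitz in $H^{-2}$, so $I$ is uniformly continuous. Hence $I(t)\to0$.

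Let $T_n\to+\infty$ be arbitrary. Choose $t_n\to+\infty$ so slowly that $t_n/T_n\to0$ and $\int_{|x|>\sqrt{T_n}}q^2(t_n)\to0$. By Lemma \ref{DIS}(1), $(q(t_n))$ has distribution $\delta_0\otimes\mu_\infty$ at scale $T_n$. By Proposition \ref{TR}(1), the distribution of $(q(T_n))$ is the image of $\mu_\infty$ by $c\mapsto(c-\la,c)$. Taking the $X$-marginal proves (\ref{vel}).

\step{Step 2. All profiles are solitons.} Suppose $\tau_{x_n}q(T_n)\wto\phi\ne0$. We may assume $x_n/T_n\to X\in\bR$. By Step 1 and Lemma \ref{DIS}(2), $X$ is finite and $\mu_\phi$ is concentrated at $X+\la$. By Proposition \ref{RIG}(1), $\phi$ is a translate of $S_{X+\la}$.

\step{Step 3. Decomposition along sequences.} Put $z_n^0:=q(T_n)$. Given $z_n^l$, pass to a subsequence along which $\|z_n^l\|_{L^\infty}$ converges, and call the limit $\frac12c_{l+1}$. If it is zero, stop and set $N=l$. Otherwise let $|z_n^l|$ attain its maximum at $x_n^{l+1}$, and extract a weak limit of $\tau_{x_n^{l+1}}z_n^l$.

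Inductively $\tau_{x_n^j}z_n^l\wto0$ for $j\le l$, so $|x_n^{l+1}-x_n^j|\to\infty$. The new limit is therefore also the limit of $\tau_{x_n^{l+1}}z_n^j$ for every $0\le j<l$. By Step 2 and $\|S_c\|_{L^\infty}=c/2$, it equals $S_{c_{l+1}}$, and the $c_j$ are nonincreasing. Put $z_n^{l+1}:=z_n^l-S_{c_{l+1}}(\cdot-x_n^{l+1})$. Along a diagonal subsequence,
\begin{equation}\label{prof}
\begin{gathered}
\tau_{x_n^j}q(T_n)\wto S_{c_j},\qquad|x_n^i-x_n^j|\to\infty\quad(i\ne j),\\
\Big\|q(T_n)-\sum_{j\le l}S_{c_j}(\cdot-x_n^j)\Big\|_{L^\infty}\to\tfrac12c_{l+1}.
\end{gathered}
\end{equation}
By Lemma \ref{MUQ}(3) and (\ref{Sid}),
\[
\mu_\infty=\sum_{j\le l}\tfrac23c_j^{3/2}\delta_{c_j}+\lim_n\mu_{z_n^l},
\]
and the last measure is positive and supported in $c\le2c_{l+1}$. Hence $\sum c_j^{3/2}<\infty$, and $\mu_\infty=\sum\frac23c_j^{3/2}\delta_{c_j}$ on $(0,\infty)$. It follows that $N$ and the $c_j$ do not depend on $(T_n)$, and that $c_j=\lim c_j(q(t))$.

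\step{Step 4. Trajectories.} Let $c$ occur exactly $d\ge1$ times in the list $(c_j)$. Choose a closed neighborhood $\mathcal U$ of $S_c$ in $\cB_M$ that contains neither $0$ nor any translate of an $S_{c_j}$ with $c_j\ne c$. Set
\[
\Gamma(t,y):=\int S_c'\,\tau_yq(t),\qquad\mathcal Z(t):=\{y:\ \Gamma(t,y)=0,\ \tau_yq(t)\in\mathcal U\}.
\]
The function $y\mapsto\int S_c'\,\tau_yS_c$ vanishes only at $y=0$, and this zero is simple. Along a sequence satisfying (\ref{prof}), it is the $C^1_{\rm loc}$ limit of $\Gamma(T_n,x_n^j+\cdot)$ whenever $c_j=c$. So exactly one point of $\mathcal Z(T_n)$ lies near each such $x_n^j$. Conversely, let $y_n\in\mathcal Z(T_n)$. By (\ref{prof}) and the choice of $\mathcal U$, along a subsequence $y_n-x_n^j$ is bounded for one of these $j$, and then it tends to $0$.

Consequently, for all large $t$, $\mathcal Z(t)$ consists of exactly $d$ simple zeros of $\Gamma(t,\cdot)$, at which $\tau_yq(t)$ is interior to $\mathcal U$. We label them in increasing order. By the implicit function theorem they are $C^1$ functions $\rho_j(t)$. Moreover (\ref{prof}) holds as $t\to+\infty$, with $\rho_j(t)$ in place of $x_n^j$.

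Since $I(t)\to0$, we have $|\rho_j|\to\infty$ and $\|f\|_{H^{-2}}\to0$. By (\ref{eqq}) and $S_c'''-6S_cS_c'=cS_c'$, we get $\rho_j'=-\Gamma_t/\Gamma_y\to c-\la$. As $u=-3q/a_\ve$, this proves (1) and (2) of Definition \ref{RES}.

\step{Step 5. Convergence in $H^1$.} Fix $\beta>-\la$ and put $z:=u-\sum_{c_j-\la\ge\beta}R_j$. Choose $-\la<\beta_0<\beta_1<\beta_2<\beta$ so that no $c_j-\la$ lies in $[\beta_0,\beta)$. By (\ref{vel}), $\int_{x>\beta_0t}q^2\to\sum_{c_j-\la\ge\beta}\|S_{c_j}\|^2$. Together with the weak convergence to the profiles, this gives
\begin{equation}\label{L2}
\|z(t)\|_{L^2(x>\beta_0t)}\to0 .
\end{equation}
With $v:=u_{xx}-\la u+a_\ve u^2$ we have $\mathfrak e_t=(\frac12v^2-u_xv_x)_x$. For a smooth nondecreasing $\chi$ with $\chi'\in C_c^\infty$, and $T\ge1$, integration by parts and the $H^1$ bound yield
\begin{equation}\label{kato}
\partial_t\int\chi(x/T)\,\mathfrak e\le-\frac1T\int\chi'(x/T)u_{xx}^2+\frac{K_\chi}T .
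\end{equation}
Fix $L$ large and $\eta$ small. Let $T\to+\infty$ and $t\in[(1-\eta)T,T]$. We use (\ref{kato}) three times.

First, take the weight $\chi_0(x/LT)$ and integrate from time $0$. With (\ref{L2}) we get $\int_{x>2LT}z_x^2(t)\le K/L+o(1)$.

Second, take $\chi'=1$ on $[\beta_1,2L]$. We find $t'\in[(1-\eta)T,T]$ with $\int_{\beta_1T}^{2LT}u_{xx}^2(t')\le K_{L,\eta}$. Interpolating with (\ref{L2}) on this interval, we get $\int_{x>\beta_1T}z_x^2(t')\le K/L+o(1)$.

Third, take $\chi=0$ on $(-\infty,\beta_1]$ and $\chi=1$ on $[\beta_2,\infty)$. By (\ref{L2}) and weak convergence,
\[
\int\chi(x/T)\,\mathfrak e(t)=E^*+\frac12\int\chi(x/T)z_x^2(t)+o(1),
\]
where the constant $E^*$ is the sum of the limiting energies of the solitons subtracted in $z$. Integrating (\ref{kato}) from $t'$ to $T$ gives $\int_{x>\beta T}z_x^2(T)\le K/L+K\eta+o(1)$. Since $L$ and $\eta$ are arbitrary, (3) of Definition \ref{RES} follows.
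\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{MT2}]
Let $\ve=\ve_n\to0$ be any sequence, and let $u_n,q_n$ be the corresponding solutions.

\step{Step 1. The interaction.} At scale $1/\ve_n$, $(q_n(0))$ has distribution $\mm_0=\delta_{X_0}\otimes\mu_{q_0}$. By Lemma \ref{DS}(1), the masses of $\mathcal T_s\mm_0$, $s\ge0$, have a finite supremum $m_*$. Let $\bar t_n\le+\infty$ be the first time at which $\|q_n\|^2=m_*+1$. The energies are bounded, so up to this time the solution exists and stays in a fixed ball $\cB_M$. If $\ve_n\bar t_n$ had a bounded subsequence, Proposition \ref{TR}(2) would give $\limsup\|q_n(\bar t_n)\|^2\le m_*$ along it. Hence $\ve_n\bar t_n\to\infty$, and $(q_n(s/\ve_n))$ has distribution $\mathcal T_s\mm_0$ for each $s$.

Let $\mm^+$ be the image of $\mu^+$ by $c\mapsto(c-\la,c)$. By (\ref{Ts}), Lemma \ref{DS} and dominated convergence, the image of $\mathcal T_s\mm_0$ by $X\mapsto X/s$ tends narrowly to $\mm^+$ as $s\to+\infty$. A diagonal argument gives times $t_n<\bar t_n$ with $\ve_nt_n\to\infty$ such that $(q_n(t_n))$ has distribution $\mm^+$ at scale $t_n$.

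The $c_j^+$ differ from $\la$ and can accumulate only at $0$. Fix $\delta>0$ with $\mu^+([\la-5\delta,\la+5\delta])=0$. By Lemma \ref{DIS}(1) and the $H^1$ bound,
\begin{equation}\label{gap}
q_n(t_n)\to0\quad\hbox{in }(L^2\cap L^\infty)(|x|\le4\delta t_n).
\end{equation}
Fix a small $\eta\in(0,\la/8]$. Let $t_n^*\in(t_n,\bar t_n]$ be maximal such that
\begin{equation}\label{boot}
|q_n(t,x)|\le\eta\qquad\hbox{for }t_n\le t<t_n^*,\quad|x|\le4\delta t .
\end{equation}
In Steps 2 and 3, $t\in[t_n,t_n^*)$, and $o(1)$ is uniform in $t$.

\step{Step 2. The refracted mass does not return.} Let $p(t):=\chi_0(x/\delta t)q_n(t)$. It solves the first line of (\ref{eqq}) with right side $f^1+f^2$, where
\[
f^1:=\chi_0(x/\delta t)f,\qquad\|f^1\|_{H^{-2}}\le K\ve e^{-\ga\delta\ve t},
\]
and $f^2$ is bounded in $H^{-2}$ and supported in $[\delta t,2\delta t]$.

Let $-c(t)/4$ be an eigenvalue of $H_{p(t)}$ with $c(t)>\la$. It is simple, and its normalized eigenfunction $\psi(t)$ is bounded and continuous in $H^2$. We have
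\[
(c(t')-c(t))\int\psi(t)\psi(t')=-4\int(p(t')-p(t))\psi(t)\psi(t').
\]
The KdV vector field is orthogonal to $\psi^2$, since its flow is isospectral. Therefore $c'=-4\langle f^1+f^2,\psi^2\rangle$.

For $x\le4\delta t$, (\ref{boot}) gives $\psi''=(p+c/4)\psi$ with $p+c/4\ge\la/8$. By comparison, $\psi$, $\psi'$ and $\psi''$ are $O(e^{-\sqrt{\la/8}\,(4\delta t-x)})$ there. Hence, for some $\ga'>0$,
\[
|c'(t)|\le K\ve e^{-\ga\delta\ve t}+Ke^{-\ga't},
\]
and the integral of this bound over $[t_n,\infty)$ is $o(1)$.

At $t=t_n$, (\ref{gap}) gives $\int D_\ka[p]-\int\chi_0(x/\delta t_n)D_\ka[q_n]\to0$, as one checks on monomials. Thus $\mu_{p(t_n)}\to\mu^+|_{(\la,\infty)}$ vaguely. By Lemma \ref{DIS}(1), $\|p(t_n)\|^2\to\mu^+((\la,\infty))$. So the largest scalings of $p(t_n)$ converge to the finitely many $c_j^+>\la$, and by the bound on $c'$ they stay within $o(1)$ of these values. Lemma \ref{MUQ}(1) now gives
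\begin{equation}\label{noreturn}
\|p(t)\|^2\ge\sum_{c_j^+>\la}\tfrac23(c_j^+)^{3/2}-o(1)\ge\|p(t_n)\|^2-o(1).
\end{equation}

\step{Step 3. The remaining interaction is small.} Take $\varphi:=\int_{-\infty}^xw$ in (\ref{mass}), and note that $\varphi(+\infty)=\pi/\ga$. If $\eta$ is small, depending only on $a$ and $\la$, then (\ref{w}) and (\ref{boot}) yield
\[
\partial_t\int\varphi u_n^2\le-\frac\la2\int wu_n^2+K\int w|u_n|^3\le-\frac\la4\int wu_n^2+K\ve e^{-\ga\delta\ve t}.
\]
Since $\ve_nt_n\to\infty$,
\[
\int\varphi u_n^2(t)\ge\frac{9\pi}{\ga a_+^2}\|p(t)\|^2-o(1),
\]
and by (\ref{gap}) equality holds up to $o(1)$ at $t=t_n$. With (\ref{noreturn}) we conclude that
\begin{equation}\label{small}
\int_{t_n}^{t_n^*}I_n\to0 .
\end{equation}

\step{Step 4. Conclusion.} Suppose that $t_n^*<\infty$ along a subsequence. We may assume $t_n/t_n^*\to s_0\in[0,1]$. At scale $t_n^*$, the distribution of $(q_n(t_n))$ is the image of $\mu^+$ by $c\mapsto(s_0(c-\la),c)$. This follows from the definition if $s_0>0$, and from the marginals if $s_0=0$. By (\ref{small}) and Proposition \ref{TR}(1), $(q_n(t_n^*))$ has distribution $\mm^+$ at scale $t_n^*$. Hence $\lim\|q_n(t_n^*)\|^2\le m_*$, and (\ref{gap}) holds with $t_n^*$ in place of $t_n$. This contradicts the maximality of $t_n^*$.

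So $t_n^*=+\infty$ for large $n$, and Proposition \ref{CON} applies to $u_n$. Since $\mu_{q_n(t_n)}\to\mu^+$, estimates (\ref{tail}) and (\ref{small}), Lemma \ref{UNI} and tightness give $\mu_\infty^{\ve_n}\to\mu^+$ narrowly.
\end{proof}

\appendix

\section{Proof of Proposition \ref{RIG}}\label{A}

For $p\in\mathcal Y\cap\cK_M$ and $k>0$, the transfer matrix and the reflection coefficient are
\[
\mathsf T(k;p):=\begin{pmatrix}A&\bar B\\B&\bar A\end{pmatrix},\qquad\mathcal R(k;p):=\frac BA .
\]
The operator norm of $\mathsf T$ is $e^d$, where $|A|=\cosh d$. Variation of constants gives $d\le\frac1{2k}\int|p|$. Given $L\ge1$, let $p^-,p^0,p^+$ be the restrictions of $p$ to $x<-L$, $|x|\le L$ and $x>L$, extended by zero. Then
\begin{equation}\label{prod}
\mathsf T(p)=\mathsf T(p^+)\,\mathsf T(p^0)\,\mathsf T(p^-).
\end{equation}

\step{Step 1. The radiation does not concentrate.} We claim that, for Borel sets $\Omega\subset(0,\infty)$ and $0<\delta<1$,
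\begin{equation}\label{ui}
\mu_p(\{-12k^2:k\in\Omega\})+\mu_p([0,\delta))\le K_L(|\Omega|+\delta)+10\|p\|^2_{L^2(|x|>L)} .
\end{equation}
By (\ref{prod}), $d\le d^-+d^0+d^+$. Since $\log\cosh3x\le9\log\cosh x$, we get
\[
\log|A|\le9\big(\log|A^-|+\log|A^0|+\log|A^+|\big).
\]
Moreover $k^2\log|A^0|\le\frac18(\int|p^0|)^2\le K_L$, and $\mu_{p^\pm}(\R)=\|p^\pm\|^2$. This bounds the first term.

For the second, let $n_p(c):=\#\{j:c_j(p)>c\}$. Imposing Dirichlet conditions at $\pm L$ gives $n_p\le n_{p^-}+n_{p^0}+n_{p^+}+2$. The Birman--Schwinger bound gives $n_{p^0}(c)\le c^{-1/2}\int|p^0|$. Hence
\[
\mu_p([0,\delta))\le\int_0^\delta\sqrt c\,n_p(c)\,dc\le\|p^-\|^2+\|p^+\|^2+K_L\delta ,
\]
and (\ref{ui}) follows. Approximating $\phi$ by functions in $\mathcal Y$ and applying (\ref{ui}) to small open intervals, we see that $\mu_\phi$ has no atom in $(-\infty,0]$.

\step{Step 2. Proof of (1).} By Step 1, $c>0$. Write $c=4\nu^2$ with $\nu>0$. Then $\|\phi\|^2=\frac{16}3\nu^3$, which is the equality case of Keller's inequality \cite{Ke}. Explicitly, let $\psi$ be the normalized eigenfunction for $-\nu^2$. We have $\int\phi\psi^2=-\nu^2-\|\psi'\|^2$, and the sharp Gagliardo--Nirenberg inequality gives $\int\psi^4\le3^{-1/2}\|\psi'\|$. Therefore
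\[
\|\phi+4\nu\psi^2\|^2\le-8\nu\big(\|\psi'\|-3^{-1/2}\nu\big)^2\le0 .
\]
So $\phi=-4\nu\psi^2$ and $\psi''=\nu^2\psi-4\nu\psi^3$. Thus $\psi^2=\frac\nu2\sech^2(\nu(x-x_0))$ and $\phi=S_c(\cdot-x_0)$.

\step{Step 3. Setting for (2).} Changing $x_n$, we may drop the term $\la q_x$ from the KdV equation. By continuity of $U(t_n)$, there are Schwartz functions $p_n$, bounded in $H^1$, such that both $p_n$ and $\tilde p_n:=\tau_{x_n}U(t_n)p_n$ tend to $\phi$ in $L^2$. By \cite{GGKM}, they have the same eigenvalues, and
\begin{equation}\label{GGKM}
\mathcal R(k;\tilde p_n)=e^{i(8k^3t_n+2kx_n)}\mathcal R(k;p_n),\qquad\tilde b_n=e^{4\nu_n^3t_n-\nu_nx_n}b_n .
\end{equation}
Here $-\nu_n^2$ is any eigenvalue of $H_{p_n}$, $\psi_n$ is its normalized eigenfunction, $b_n:=\lim_{x\to+\infty}e^{\nu_nx}|\psi_n(x)|$, and $\tilde b_n$ is the same quantity for $\tilde p_n$.

Let $\Lambda_n:=t_n+|x_n|$. For fixed $L$,
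\begin{equation}\label{sigma}
\sigma_n:=\int_L^\infty(\tilde p_n-p_n)=O(\Lambda_n^{1/2}).
\end{equation}
Indeed, by the equation, $\int\chi_0(x/\Lambda_n)U(t)p_n$ has time derivative $O(1/\Lambda_n)$. By the Cauchy--Schwarz inequality, replacing this cutoff by $\one_{x>L}$ or by $\one_{x>x_n+L}$ costs $O(\Lambda_n^{1/2})$.

\step{Step 4. There is no radiation.} Fix a compact interval $\mathcal I\subset(0,\infty)$ and a small $\delta>0$. By Kolmogorov's weak type inequality, the boundary values of the Cauchy transform of a measure of mass $\|p\|^2$ exceed $s$ in modulus on a set of measure at most $K\|p\|^2/s$. We apply this to (\ref{trace}), and use $|B|^2=|A|^2-1$. If $\|p\|$ is small enough, then
\[
\big\|\mathsf T(k;p)-\operatorname{diag}\big(e^{\frac i{2k}\int p},e^{-\frac i{2k}\int p}\big)\big\|\le\delta
\]
for $k\in\mathcal I$ outside a set of measure $\delta$.

Choose $L$ so that this applies to all the tails $p_n^\pm$ and $\tilde p_n^\pm$. The matrices $\mathsf T(p_n^0)$ and $\mathsf T(\tilde p_n^0)$ converge to $\mathsf T(\phi^0)$ uniformly on $\mathcal I$. By (\ref{prod}) and $\|\mathsf T\|\le2|A|$, for large $n$ and outside a set of measure $2\delta$,
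\begin{equation}\label{Rn}
\mathcal R(k;p_n)=e^{-\frac ik\int_L^\infty p_n}\,\mathcal R(k;\phi^0)+O(\delta),
\end{equation}
with an absolute constant. The same holds for $\tilde p_n$. Then (\ref{GGKM}) gives
\[
\int_{\mathcal I}|\mathcal R(k;\phi^0)|\,|1-e^{i\vartheta_n}|\,dk\le K\delta,\qquad\vartheta_n:=8k^3t_n+2kx_n+\sigma_n/k ,
\]
where $K$ depends only on $\mathcal I$.

By (\ref{sigma}), a subsequence of $\vartheta_n/\Lambda_n$ converges in $C^2(\mathcal I)$ to a nonconstant polynomial. Integrating by parts away from its critical points, we see that $e^{i\vartheta_n}\wto0$ in $L^2(\mathcal I)$. Hence $\int_{\mathcal I}|\mathcal R(k;\phi^0)|\le K\delta$, and (\ref{Rn}) gives $\limsup\int_{\mathcal I}|\mathcal R(k;p_n)|\le K\delta$.

As $\delta$ is arbitrary, $\log|A(\cdot;p_n)|=-\frac12\log(1-|\mathcal R(\cdot;p_n)|^2)$ tends to $0$ in measure on $\mathcal I$. It is uniformly integrable by (\ref{ui}), so it tends to $0$ in $L^1(\mathcal I)$. Thus $\mu_\phi((-\infty,0))=0$. By Step 1, $\mu_\phi((-\infty,0])=0$.

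\step{Step 5. There is only one eigenvalue.} Let $-\nu^2$ be a negative eigenvalue of $H_\phi$, with normalized eigenfunction $\psi$. There are eigenvalues $-\nu_n^2\to-\nu^2$ of $H_{p_n}$ and $H_{\tilde p_n}$ whose eigenfunctions converge to $\psi$ in $H^2$, up to sign.

Choose $L$ large with $\psi'(L)\ne\nu\psi(L)$. This is possible, since otherwise $\psi$ would be a multiple of $e^{\nu x}$ near $+\infty$. By Lemma \ref{MUQ}(1) we may also assume $c_1(p_n^+),c_1(\tilde p_n^+)\le\nu^2$. The Wronskian of the two Jost solutions of $p_n^+$ at $k=i\nu_n$ is $2\nu_nA(i\nu_n;p_n^+)$. Evaluating it at $x=L$ and using (\ref{trace}), we get
\[
e^{\nu_nL}|\nu_n\psi_n(L)-\psi_n'(L)|=2\nu_nb_nA(i\nu_n;p_n^+)=b_n\exp\Big(\frac1{2\nu_n}\int_L^\infty p_n+O(1)\Big).
\]
The left side has a positive limit, and the same holds for $\tilde p_n$. By (\ref{GGKM}),
\[
4\nu_n^3t_n-\nu_nx_n+\frac{\sigma_n}{2\nu_n}=O(1).
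\]
With (\ref{sigma}), this forces $x_n/t_n\to4\nu^2$. So $H_\phi$ has at most one negative eigenvalue. By Step 4, $\mu_\phi$ is concentrated at one point, and (2) follows from (1). \qed

\section{Identities for the soliton and proof of Lemma \ref{SYM}}\label{B}

The function $S_c=-\frac c2\sech^2(\frac12\sqrt c\,x)$ satisfies
\begin{equation}\label{Sid}
S_c''=cS_c+3S_c^2,\qquad\int S_c^2=\tfrac23c^{3/2},\qquad\int S_c^3=-\tfrac4{15}c^{5/2},\qquad\mu_{S_c}=\tfrac23c^{3/2}\delta_c .
\end{equation}
The last identity follows from Lemma \ref{MUQ}(1), because $-c/4$ is an eigenvalue of $H_{S_c}$. With $\nu=\frac12\sqrt c$, the functions $e^{\mp\ka x}(\ka\pm\nu\tanh\nu x)$ solve $H_{S_c}\psi=-\ka^2\psi$. Hence, for $q=S_c$,
\begin{equation}\label{gS}
g-\frac1{2\ka}=-\frac{S_c}{\ka(4\ka^2-c)} .
\end{equation}

\step{The case $c\le0$.} Here $c=-3\xi^2$ and $\omega=\xi^2/4$. We saw in the proof of Lemma \ref{MUQ} that $\langle D_\ka\rangle=\Phi_\ka$. The multiplier of $\mathcal L$ is $1/(4\ka(\omega+\ka^2))$, so
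\[
\langle J_\ka\rangle=12\ka^2\Phi_\ka-\frac3{2\ka(\omega+\ka^2)}-\frac3{4\ka^3}=-12\omega\Phi_\ka=c\,\Phi_\ka .
\]
Differentiating the quadratic part of $\int D_\ka$ in the direction $3q_{xx}-\la q$ gives $\langle\Sigma_\ka\rangle=2(c-\la)\Phi_\ka$.

\step{The case $c>0$.} By (\ref{defmu}) and (\ref{Sid}), $\langle D_\ka\rangle=\Phi_\ka$. Applying (\ref{bal}) with $f=0$ to the traveling wave $S_c(x-(c-\la)t)$ gives $J_\ka-2\partial_x^2D_\ka=cD_\ka$. Thus $\langle J_\ka\rangle=c\,\Phi_\ka$.

By the resolvent identity, the $L^2$ gradient of $\int D_\ka$ is $\frac1{2\ka}\partial_\ka(g-\frac1{2\ka})$. At $S_c$ it is a multiple of $S_c$, by (\ref{gS}). Consequently
\[
\int\Sigma_\ka[S_c]=\frac{\int S_c(3S_c''-\la S_c-3S_c^2)}{\int S_c\,\partial_cS_c}\ \partial_c\big(\|S_c\|^2\Phi_\ka(c)\big).
\]
By (\ref{Sid}), the numerator is $c^{3/2}(\frac25c-\frac23\la)$ and the denominator is $\frac12c^{1/2}$. Their quotient is $\frac45c(c-\frac53\la)$, the coefficient in (\ref{ODE}). Hence $\langle\Sigma_\ka\rangle=\mathcal G\Phi_\ka$. \qed

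\end{document}
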